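\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{asH}{Assumption (H)}
\newtheorem*{asM}{Assumption (Mix$^+$)}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Ms}{\mathbb M_0^{\operatorname{sym}}}
\newcommand{\Bb}{\bar{\boldsymbol B}}
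\newcommand{\bb}{\bar{\boldsymbol b}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\loc}{{\operatorname{loc}}}
\newcommand{\step}[2]{\medskip\noindent\textit{Step} #1. #2\\}

\title[Sharp homogenization of suspensions without separation]{Sharp quantitative homogenization\\ of random suspensions without uniform separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove sharp homogenization rates for a steady Stokes fluid containing random rigid particles, with no condition on particle shapes or on interparticle distances. Under a multiscale variance inequality, it is enough that the diameter of the connected components of the solid phase have a finite moment of some order $>d^2$. This is automatic for disjoint particles of bounded size, and it holds for the Poisson Boolean model in its whole subcritical phase. We obtain optimal corrector estimates and, in bounded domains, operator-norm error bounds of order $\e^{1/2}$ in $H^1$ and of order $\e$ in $\Ld^2$, the latter with a factor $|\log\e|^{1/2}$ if $d=2$. We also prove matching lower bounds.

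\bigskip\noindent
{\sc MSC-class:} 35R60; 35B27; 76M50; 76D07; 60K35.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let us first describe the model. A random closed set $\Ic\subset\R^d$, $d\ge2$, represents the union of the particles. The fluid occupies a smooth bounded domain $U$, and the particles are shrunk by a factor $\e\in(0,1]$. Those near the wall may be kept or discarded: we let $\Ic_\e(U)$ be any random measurable subset of $U\cap\e\Ic$ that contains all connected components of $\e\Ic$ at distance at least $4\e$ from $\R^d\setminus U$. The incompressible velocities that are rigid on the particles form the space
\[V_\e:=\big\{v\in H^1_0(U)^d:\ \Div(v)=0,\ \ \D(v)=0\text{ a.e.\ in }\Ic_\e(U)\big\},\]
where $\D(v)$ is the symmetrized gradient. A force $f$ acting on the fluid generates the velocity $u_\e\in V_\e$ defined by
\begin{equation}\label{eq:Stokes}
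2\int_U\D(u_\e):\D(v)=\int_{U\setminus\Ic_\e(U)}f\cdot v\qquad\text{for all }v\in V_\e.
\end{equation}
For smooth disjoint particles, this is the weak form of the Stokes system with no-slip conditions and with zero force and torque on each particle. The expected limit $\bar u\in H^1_0(U)^d$ solves
\begin{equation}\label{eq:hom}
-\Div(2\Bb\D(\bar u))+\nabla\bar P=(1-\lambda)f,\qquad\Div(\bar u)=0,\qquad\text{in }U,
\end{equation}
where $\Bb$ is the effective viscosity and $\lambda:=\Pm[0\in\Ic]$.

Duerinckx and Gloria proved this convergence in~\cite{DG21} and quantified it in~\cite{DG22}. Under a multiscale variance inequality, they obtained optimal corrector bounds and showed that the two-scale expansion error is $O((\e\mu_d(\frac1\e))^{1/2})$ in $H^1(U)$, where
\[\mu_d(r):=1\quad\text{if }d>2,\qquad\mu_2(r):=\log(2+r)^{1/2}.\]
These results require particles of bounded size, with uniformly $C^2$ boundaries, whose convex hulls are separated by a deterministic distance. This excludes the basic models of hard spheres, which have arbitrarily small gaps. The separation condition was relaxed in~\cite{D22} to moment bounds on interparticle distances, and in~\cite{DG23} to moment bounds on clusters of close particles; see also~\cite{GVGL} for the scalar problem. Those works prove homogenization without a rate, and we know of no rate without uniform separation.

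We improve the theorem of~\cite{DG22} in two ways.
\begin{enumerate}[(I)]
\item We remove the separation and regularity hypotheses, under the same mixing condition. For disjoint particles of bounded size, nothing is assumed in their place. Particles may also touch, overlap, or be unbounded, subject to one moment condition on connected components; cf.~Theorems~\ref{th:cor} and~\ref{th:hom}.
\smallskip\item We find the exact rates in bounded domains. The two-scale expansion error is of order $\e^{1/2}$ in $H^1(U)$, with no logarithm if $d=2$, and the homogenization error is of order $\e\mu_d(\frac1\e)$ in $\Ld^2(U)$, the square of the bound that follows from~\cite{DG22}. Both estimates hold in operator norm, and neither can be improved; cf.~Theorems~\ref{th:hom} and~\ref{th:opt}.
\end{enumerate}
Two parts of~\cite{DG22} are not extended to general geometries. We do not discuss large-scale Schauder theory, and we estimate the pressure only for uniformly separated smooth particles. (In general it is not even determined by~\eqref{eq:Stokes}, as particles may enclose fluid cavities.)

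\medskip
Let us place the proof in context. As in~\cite{DG22}, we combine sensitivity calculus, perturbative regularity, and buckling, a scheme that originates in~\cite{GO,JO}. Its adaptation to unbounded coefficients, based on hole filling above a random scale, is due to Clozeau, Gloria, and Qi~\cite{CGQ,GQ}. Other degenerate scalar problems are treated in~\cite{BK,AK}, and separated holes in~\cite{BCCV}. The extension of fluxes into stiff inclusions goes back to Jikov, cf.~\cite[Chapter~3]{JKO} and~\cite{D22}. The use of duality to reach sharp $\Ld^2$ rates is classical for uniformly elliptic coefficients, see~\cite{Suslina,Gu} in the periodic case and~\cite{AKM,WX} in the random case. Random boundary layers are analyzed in~\cite{BFJR}, and elasticity with periodic rigid inclusions in~\cite{LD}.

The present setting raises three difficulties.
\begin{enumerate}[\quad---]
\item Nothing is assumed on clusters of close particles. In~\cite{DG23} they are controlled for processes built from independent variables. We show that the variance inequality alone turns a finite-size criterion into superalgebraic decay.
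\smallskip\item The local pressure and trace estimates used throughout~\cite{DG22} are not available. We write velocities as divergences of skew-symmetric potentials. The Stokes system then becomes a local fourth-order problem without pressure, in which a cluster of any shape is made rigid by a mere cut-off.
\smallskip\item Truncating the corrector at the wall costs a logarithm if $d=2$. We subtract instead its average at the scale of the distance to the wall, and we then restore both constraints.
\end{enumerate}

\subsection*{Notation}
\begin{enumerate}[\quad$\bullet$]
\item We use $(\nabla u)_{ij}=\partial_ju_i$, $\Div(A)_i=\partial_jA_{ij}$, and $\partial_Eu=E:\nabla u$. Repeated indices are summed, and repeated indices $E,E'$ run over an orthonormal basis of the space $\Ms$ of symmetric trace-free matrices.
\item We write $B=B_1(0)$, $[h]_r(x)=(\fint_{B_r(x)}|h|^2)^{1/2}$, $[h]=[h]_1$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. We fix $0\le\chi\in C^\infty_c(B)$ with $\int\chi=1$ and set $\chi_r=r^{-d}\chi(\frac\cdot r)$.
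\item The norm of $\Ld^q(\Omega)$ is $\|\cdot\|_q$, and $M$ is the Hardy--Littlewood maximal operator. For stationary $h$ and $q>1$, the maximal ergodic theorem gives $\|Mh\|_q\lesssim_q\|h\|_q$.
\item Constants $C$, and those implicit in $\lesssim,\gtrsim,\ll,\gg$, depend on $d$, $U$, $\chi$, and the law of $\Ic$. Further dependence is shown by subscripts.
\end{enumerate}

\section{Main results}

\subsection{Assumptions}
Let $\Delta$ be the supremum of the diameters of the connected components of $\Ic$ that meet $B$, with $\Delta=0$ if there is none.

\begin{asH}
The random closed set $\Ic$ is stationary and ergodic, and $\E[\Delta^\kappa]<\infty$ for some $\kappa>d^2$.
\end{asH}

The mixing condition is that of~\cite{DG22}. For a random variable $Y=Y(\Ic)$, let $\partial_{y,\ell}Y$ be its essential oscillation given $\Ic\setminus B_\ell(y)$, cf.~\cite{DG1}. We only use that it is bounded by $2\sup|Y(\Ic')-Y(\Ic)|$, where $\Ic'$ runs over closed sets that coincide with $\Ic$ outside $B_\ell(y)$.

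\begin{asM}
There is a weight $\pi:\R^+\to\R^+$, with $\pi(\ell)\le C_p\langle\ell\rangle^{-p}$ for all $p<\infty$, such that for all $Y=Y(\Ic)$,
\[\operatorname{Var}[Y]\le\E\bigg[\int_0^\infty\int_{\R^d}(\partial_{y,\ell+1}Y)^2\,dy\,\langle\ell\rangle^{-d}\pi(\ell)\,d\ell\bigg].\]
\end{asM}

Both assumptions are in force from now on. Note that (H) concerns $\Ic$ itself and not a fattening of it. Here are two classes of examples.
\begin{enumerate}[\quad$\bullet$]
\item For a locally finite union of disjoint compact sets of bounded diameter, $\Delta$ is bounded. This covers the setting of~\cite{DG22}. It also covers hard spheres given by the Mat\'ern processes or by random parking, with no safety distance; see~\cite{DG2} for (Mix$^+$).
\smallskip\item The union of closed unit balls centered at Poisson points satisfies (Mix$^+$), cf.~\cite{DG2}, and $\Delta$ has exponential tails at every subcritical intensity, cf.~\cite{DCRT}. At supercritical intensities, a component of positive density moves as one rigid body, so that no sublinear corrector exists. Only the critical intensity is left out.
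\end{enumerate}

\subsection{Corrector estimates}
Following~\cite{DG21,DG23}, for $E\in\Ms$ we set
\begin{multline}\label{eq:cell}
E:\Bb E:=\inf\Big\{\E\big[|\!\D(\psi)+E|^2\big]:\ \psi\in\Ld^2(\Omega;H^1_\loc(\R^d)^d),\ \nabla\psi\text{ stationary},\\
\E[\nabla\psi]=0,\ \Div(\psi)=0,\ \D(\psi)+E=0\text{ a.e.\ in }\Ic\Big\}.
\end{multline}

\begin{theor}[Corrector estimates]\label{th:cor}
Problem~\eqref{eq:cell} has a unique minimizer $\psi_E$ with $\fint_B\psi_E=0$, and it defines a symmetric map $\Bb\ge\Id$ on $\Ms$. For all $q<\infty$, $g\in C^\infty_c(\R^d)$, $x\in\R^d$, and $|E|=1$,
\[\|[\nabla\psi_E]\|_q\lesssim_q1,\qquad\Big\|\int_{\R^d}g\nabla\psi_E\Big\|_q\lesssim_q\|g\|_{\Ld^2(\R^d)},\qquad\|[\psi_E](x)\|_q\lesssim_q\mu_d(|x|).\]
\end{theor}

\subsection{Quantitative homogenization result}
Let $\Gc_\e f\in V_\e$ solve~\eqref{eq:Stokes} with right-hand side $\int_Uf\cdot v$, and let $\bar\Gc f$ solve~\eqref{eq:hom} with right-hand side $f$. Thus
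\[u_\e=\Gc_\e(f\mathds1_{U\setminus\Ic_\e(U)}),\qquad\bar u=(1-\lambda)\bar\Gc f.\]
By regularity theory for constant-coefficient Stokes systems~\cite{ADN,GM}, $\bar\Gc$ maps $\Ld^p(U)$ into $W^{2,p}(U)$ for $2\le p<\infty$ and preserves smoothness. We extend $\bar\Gc f$ to $\R^d$ by a fixed Sobolev extension operator.

\begin{theor}[Sharp homogenization rates]\label{th:hom}\
\begin{enumerate}[(i)]
\item There are random variables $\Xc_\e$, with $\sup_\e\|\Xc_\e\|_q<\infty$ for all $q<\infty$, such that almost surely, for all $f\in\Ld^2(U)^d$,
\begin{align}
\big\|\Gc_\e f-\bar\Gc f-\e\psi_E(\tfrac\cdot\e)\,\chi_\e\ast\partial_E\bar\Gc f\big\|_{H^1(U)}&\le\Xc_\e\,\e^{\frac12}\|f\|_{\Ld^2(U)},\label{eq:H1}\\
\|\Gc_\e f-\bar\Gc f\|_{\Ld^2(U)}&\le\Xc_\e\,\e\mu_d(\tfrac1\e)\|f\|_{\Ld^2(U)}.\label{eq:L2}
\end{align}
\item For $f\in W^{1,\infty}(U)^d$ and $q<\infty$, the solutions of~\eqref{eq:Stokes} and~\eqref{eq:hom} satisfy
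\begin{align}
\big\|u_\e-\bar u-\e\psi_E(\tfrac\cdot\e)\partial_E\bar u\big\|_{\Ld^q(\Omega;H^1(U))}&\lesssim_q\e^{\frac12}\|f\|_{W^{1,\infty}(U)},\label{eq:H1b}\\
\|u_\e-\bar u\|_{\Ld^q(\Omega;\Ld^2(U))}&\lesssim_q\e\mu_d(\tfrac1\e)\|f\|_{W^{1,\infty}(U)}.\nonumber
\end{align}
If $\bar u$ has compact support in $U$, then $\e^{1/2}$ can be replaced by $\e\mu_d(\frac1\e)$ in~\eqref{eq:H1b}, with a constant depending on the support.
\smallskip\item Suppose in addition that the particles are uniformly $C^2$ and uniformly separated as in~\cite[Assumption~(H$_\delta$)]{DG22}. Let $\Ic_\e(U)$, the fluid pressure $P_\e$, the corrector pressure $\Sigma_E$, and the effective matrix $\bb$ be as in~\cite[Theorem~6]{DG22}. Then
\[\Big\|\inf_{c\in\R}\big\|P_\e-\bar P-\bb:\D(\bar u)-(\Sigma_E\mathds1_{\R^d\setminus\Ic})(\tfrac\cdot\e)\partial_E\bar u-c\big\|_{\Ld^2(U\setminus\Ic_\e(U))}\Big\|_q\lesssim_q\e^{\frac12}\|f\|_{W^{1,\infty}(U)}.\]
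\end{enumerate}
\end{theor}

\begin{theor}[Lower bounds]\label{th:opt}
Let $\lambda>0$, and let $f\in C^\infty(\overline U)^d$ be such that $\bar u\not\equiv0$. There is $c>0$ such that the following hold for all small $\e$.
\begin{enumerate}[(i)]
\item If $\D(\bar u)\not\equiv0$ on $\partial U$, then $\|u_\e-\bar u-\e\psi_E(\frac\cdot\e)\partial_E\bar u\|_{\Ld^2(\Omega;H^1(U))}\ge c\,\e^{1/2}$.
\item We have $\|u_\e-\bar u\|_{\Ld^2(\Omega\times U)}\ge c\,\e$.
\item If $d=2$, if $\Ic$ is a subcritical Poisson Boolean model of unit discs, and if $\Ic_\e(U)=U\cap\e\Ic$, then $\|\Gc_\e f-\bar\Gc f\|_{\Ld^2(\Omega\times U)}\ge c\,\e\mu_2(\frac1\e)$.
\end{enumerate}
Items (i) and (ii) also hold with $(\Gc_\e f,\bar\Gc f)$ in place of $(u_\e,\bar u)$.
\end{theor}

\section{Clusters of close particles}

By~\cite[Proposition~1.10(ii)]{DG1} and the decay of $\pi$, Assumption (Mix$^+$) implies for all $1\le q<\infty$ and $m<\infty$,
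\begin{equation}\label{eq:SG}
\|Y-\E[Y]\|_{2q}^2\lesssim_{q,m}\sup_{\ell\ge1}\,\ell^{-m}\Big\|\int_{\R^d}(\partial_{y,\ell}Y)^2dy\Big\|_q.
\end{equation}
Given $\delta\in(0,1]$, the connected components $K$ of the open set $\Ic+\delta B$ are called \emph{clusters}. For a bounded cluster with barycenter $x_K$, we set
\[R_K:=1+\diam K,\qquad B_K^j:=B_{jR_K}(x_K),\qquad B_K:=B_K^1\supset K.\]

\begin{prop}[Cluster estimate]\label{prop:clust}
There is $\delta\in(0,1]$ such that almost surely all clusters are bounded, and such that the stationary $1$-Lipschitz field
\[\rho(x):=1\vee\sup_K\big(12R_K-|x-x_K|\big)\]
has finite moments of all orders. Moreover, there is a stationary $1$-Lipschitz field $r_\diamond\ge\rho$, with finite moments of all orders, such that
\begin{equation}\label{eq:rd}
\fint_{B_r(x)}\rho^{d(d+6)}\lesssim1\qquad\text{for all }x\in\R^d\text{ and }r\ge r_\diamond(x).
\end{equation}
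\end{prop}

\subsection{Preliminary}\label{sec:prel}
We record two deterministic facts. First, $\rho\ge R_K$ on $B_K^{11}$. As clusters are disjoint and each contains a ball of radius $\delta$, we get for $k\ge0$,
\begin{equation}\label{eq:overlap}
\sum_KR_K^k\mathds1_{B_K^{11}}\lesssim\rho^{d+k}.
\end{equation}
Second, let $\Ic'$ coincide with $\Ic$ outside $B_\ell(y)$, with $\ell\ge1$. Call a cluster of $\Ic$ or of $\Ic'$ \emph{affected} if it meets $B_{\ell+2}(y)$. The two sets have the same unaffected clusters, and they coincide in these. An affected cluster of $\Ic$ satisfies $11R_K\le\rho(y)+\ell+2$, and the affected clusters of $\Ic'$ lie in the union of $B_{\ell+1}(y)$ and of those of $\Ic$. Hence
\begin{equation}\label{eq:affected}
B_K^{12}\subset B_{t(y)}(y)\quad\text{for all affected }K,\qquad\text{where }t(y):=C(\ell+\rho(y)).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:clust}}
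For $\delta\in[0,1]$, call a point $x$ \emph{$L$-bad} if $(\Ic+\delta\overline B)\cap\overline B_L(x)$ contains a continuum (a compact connected set) of diameter at least $L/2$. Let $p_\delta(L)$ be the probability that $0$ is $L$-bad, and set
\[N(R,L):=L^{-d}\big|\{x\in B_R:x\text{ is $L$-bad}\}\big|,\qquad\E[N(R,L)]=|B|(\tfrac RL)^dp_\delta(L).\]
In Steps~1 and~2, constants are independent of $\delta$.

\step1{Comparison of scales.}
Let $z$ be a point of a continuum of diameter at least $L$. By the boundary bumping theorem, some subcontinuum joins $z$ to $\partial B_{L/2}(z)$ within $\overline B_{L/2}(z)$. If this subcontinuum lies in $\Ic+\delta\overline B$, then all points of $B_{L/2}(z)$ are $L$-bad. Now, for $R\ge2L$, the $\frac L2$-neighborhood of a continuum of diameter at least $R/2$ has volume $\gtrsim L^{d-1}R$. Therefore,
\begin{equation}\label{eq:compare}
p_\delta(R)\le\Pm\big[N(2R,L)\ge\tfrac1C\tfrac RL\big]\lesssim(\tfrac RL)^{d-1}p_\delta(L)\qquad\text{for }R\ge2L.
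\end{equation}

\step2{Self-improvement: with $a:=1+\kappa/d$, for all $L\ge1$ and $k<\infty$,}
\vspace{-\baselineskip}
\begin{equation}\label{eq:improve}
p_\delta(L)\le L^{d-\kappa}\quad\Longrightarrow\quad p_\delta(L^a)\le C_kL^{-ak}.
\end{equation}
Let $100\le L\le R\le L^{2a}$, and first let $1\le\ell\le L/100$. A modification of $\Ic$ in $B_\ell(y)$ only changes the status of points in $B_{2L}(y)$, so that $\partial_{y,\ell}N(R,L)\lesssim1$. If this oscillation is not zero, then some $x\in B_R\cap B_{2L}(y)$ is $L$-bad for $\Ic$ or for one of its modifications. The corresponding continuum contains a point $z$ with $|z-y|\ge L/4$, hence a subcontinuum joining $z$ to $\partial B_{L/8}(z)$ within $\overline B_{L/8}(z)$. The latter avoids $B_{\ell+1}(y)$, so it lies in $\Ic+\delta\overline B$. All points of $B_{L/8}(z)\subset B_{3R}\cap B_{4L}(y)$ are thus $\frac L4$-bad for $\Ic$ itself. This shows
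\[(\partial_{y,\ell}N(R,L))^2\lesssim L^{-d}\big|\{x\in B_{3R}\cap B_{4L}(y):x\text{ is $\tfrac L4$-bad}\}\big|,\]
and the integral over $y$ is $\lesssim L^dN(3R,\frac L4)$. For $\ell>L/100$, this integral is trivially $\lesssim R^{2d}(R+\ell)^d\lesssim\ell^{6ad}$. By~\eqref{eq:SG} and Young's inequality,
\[\|N(R,L)\|_{2q}\le C(\tfrac RL)^dp_\delta(L)+C_qL^d+\|N(3R,\tfrac L4)\|_q.\]
Now assume $p_\delta(L)\le L^{d-\kappa}$, and take $R=L^a$, so that $(R/L)^d=L^\kappa$. For $L\gg_j1$, we iterate the last inequality $j$ times and use~\eqref{eq:compare} to get
\[\|N(2R,4^jL)\|_{2^j}\lesssim_jL^d+L^\kappa\max_{0\le i\le j}p_\delta(4^iL)\lesssim_jL^d.\]
Markov's inequality in~\eqref{eq:compare}, with $4^jL$ in place of $L$, then yields $p_\delta(R)\lesssim_jL^{-2^j(\kappa/d-d)}$. Since $\kappa>d^2$ and $j$ is arbitrary, \eqref{eq:improve} follows; bounded values of $L$ are absorbed in $C_k$.

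\step3{Moments of $\rho$.}
Assumption (H) gives $p_0(L)\lesssim L^d\,\Pm[\Delta\ge L/2]=o(L^{d-\kappa})$. Fix $L_0\ge2$ with $p_0(L_0)<L_0^{d-\kappa}$ and $L_0^d\ge C_\kappa$. A Hausdorff limit of continua is a continuum and $\Ic$ is closed, so $p_\delta(L_0)\downarrow p_0(L_0)$ as $\delta\downarrow0$. We fix $\delta>0$ such that $p_\delta(L_0)\le L_0^{d-\kappa}$. By induction, the hypothesis in~\eqref{eq:improve} holds at all scales $L_0^{a^n}$. Its conclusion, together with~\eqref{eq:compare} for intermediate scales, gives $p_\delta(L)\lesssim_kL^{-k}$ for all $k$.

In particular all clusters are bounded. If $\rho(0)>s\gg1$, there is a cluster with $12R_K>s\vee|x_K|$, and then $N(CL,L)\gtrsim1$ for some dyadic $L\gtrsim s$. A union bound gives $\Pm[\rho(0)>s]\lesssim_ks^{-k}$.

\step4{Construction of $r_\diamond$.}
Let $p:=d(d+6)$. By~\eqref{eq:affected}, a modification in $B_\ell(y)$ changes $\rho$ only in $B_{t(y)}(y)$, where both versions of $\rho$ are $\lesssim t(y)$. For $r\ge1$ we thus have
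\[\partial_{y,\ell}\fint_{B_r}\rho^p\lesssim r^{-d}\,t(y)^{p+d}\mathds1_{|y|\le r+t(y)}\lesssim r^{-d}\,t(y)^{p+2d}\langle y/r\rangle^{-d},\]
and~\eqref{eq:SG} yields $\|\fint_{B_r}\rho^p-\E[\rho^p]\|_q\lesssim_qr^{-d/2}$. Let $r_0(x)\ge1$ be the smallest dyadic number such that $\fint_{B_r(x)}\rho^p\le2\E[\rho^p]$ for all dyadic $r\ge r_0(x)$. It has finite moments by a union bound, and $r_\diamond(x):=\rho(x)\vee\inf_y(r_0(y)+|x-y|)$ has the stated properties.\qed

\subsection{Making a cluster rigid}
The value of $\delta$ is now fixed. A \emph{potential} is an $H^2_\loc$ field $A$ of skew-symmetric matrices; note that $\Div(A)$ is then divergence-free. We use two results of Costabel and McIntosh~\cite{CM}.
\begin{enumerate}[\quad(P1)]
\item Given $\vartheta\in C_c^\infty(B)$ with $\int\vartheta=1$, and writing $v\wedge z=v\otimes z-z\otimes v$, the formula
\[A(x)=\int_B\vartheta(z)\int_0^1s^{d-2}\,v(z+s(x-z))\wedge(x-z)\,ds\,dz\]
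defines a bounded map $v\mapsto A$ from $H^1(B)$ to $H^2(B)$, and $\Div(A)=v$ if $\Div(v)=0$.
\item A compactly supported divergence-free $v\in H^1(\R^d)^d$ is the divergence of a compactly supported potential.
\end{enumerate}
For a bounded cluster $K$, let $\eta_K$ be the convolution of $\chi_{\delta/4}$ with the indicator function of $(\Ic\cap K)+\frac\delta2B$. Then $\eta_K\in C_c^\infty(K)$, $\eta_K=1$ near $\Ic\cap K$, and $\|\eta_K\|_{C^2}\lesssim1$. Let $\Pi_K$ be the orthogonal projection of $\Ld^2(B_K)$ onto affine functions, and set $T_KA:=\eta_K(A-\Pi_KA)$. Then $A-T_KA$ is affine near $\Ic\cap K$, and by Poincar\'e's inequality,
\begin{equation}\label{eq:TK}
\|T_KA\|_{H^2(\R^d)}\lesssim R_K^2\|\nabla^2A\|_{\Ld^2(B_K)}.
\end{equation}

\begin{lem}\label{lem:wK}
To each divergence-free $v\in H^1(B_K)^d$ we can associate a divergence-free $w_K[v]\in H^1_0(K)^d$, which is a linear function of $\D(v)|_{\Ic\cap K}$ only, such that
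\[\D(w_K[v])=\D(v)\text{ a.e.\ in }\Ic\cap K,\qquad\|\nabla w_K[v]\|_{\Ld^2(K)}\lesssim R_K^2\|\!\D(v)\|_{\Ld^2(B_K)}.\]
\end{lem}

\begin{proof}
Subtracting a rigid motion from $v$, and using Korn's inequality and the rescaled form of (P1), we find a potential $A$ in $B_K$ with $\D(\Div A)=\D(v)$ and $\|\nabla^2A\|_{\Ld^2(B_K)}\lesssim\|\!\D(v)\|_{\Ld^2(B_K)}$. The field $\Div(T_KA)$ satisfies the constraints and the bound. Let $w_K[v]$ be the field of least Dirichlet energy that satisfies the constraints.
\end{proof}

By Korn's inequality, the fields $\D(v)$ with $v$ as above form a closed subspace of $\Ld^2(B_K)^{d\times d}$. We define $S_K\D(v):=\D(w_K[v])$ on this subspace and $S_K:=0$ on its orthogonal complement. The operator $S_K$ and its adjoint $S_K^*$ have norm $\lesssim R_K^2$. They act on fields on $\R^d$ by restriction to $B_K$ and extension by zero, and their values are symmetric and trace-free. For every $F\in\Ld^2(B_K)^{d\times d}$,
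\begin{equation}\label{eq:SK}
\int_{B_K}S_K^*F:\nabla v=0\qquad\text{if $\Div(v)=0$ in $B_K$ and $\D(v)=0$ a.e.\ in $\Ic\cap K$}.
\end{equation}

\section{Perturbative weighted regularity}

We work with a regularized problem, for which all moments are finite a priori. Given $\tau\in(0,1]$, let $\Kc_\tau$ be the set of clusters with $R_K\le1/\tau$, and define
\[\Jc_\tau:=\bigcup_{K\in\Kc_\tau}\Ic\cap K,\qquad\Dc A:=(\nabla^2A,\tau\nabla A,\tau^2A).\]
A potential is \emph{admissible} if $\D(\Div A)=0$ a.e.\ in $\Jc_\tau$. Given a field $G$, we look for an admissible $A$ such that
\begin{equation}\label{eq:massive}
\int_{\R^d}(\Dc A+G)\cdot\Dc\Phi=0\qquad\text{for all compactly supported admissible }\Phi.
\end{equation}
Lemma~\ref{lem:wp} below provides a solution $A_G$ whenever $[G]$ is bounded. Constants are independent of $\tau$ unless otherwise indicated. The goal of this section is the following.

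\begin{prop}\label{prop:weight}
Up to replacing $r_\diamond$ by $r_\diamond\vee C$, there are $\beta,\theta\in(0,1)$ with the following properties.
\begin{enumerate}[(i)]
\item For all $r_\diamond(0)\le r\le R$,
\[\int_{B_r}|\Dc A_G|^2\lesssim r^\beta R^{d-\beta}\Big(\fint_{B_R}|\Dc A_G|^2+\sup_{s\ge r}\fint_{B_s}|G|^2\Big).\]
\item For all $G\in\Ld^2(\R^d)$ and $0\le h\in\Ld^1_\loc(\R^d)$,
\[\int_{\R^d}H^\theta|\Dc A_G|^2\lesssim\int_{\R^d}H^\theta|G|^2,\qquad\text{where }H(x):=\sup_{r\ge r_\diamond(x)}\fint_{B_r(x)}h.\]
\end{enumerate}
\end{prop}

\subsection{Preliminary}
Multiplication by a smooth function $\eta$ destroys admissibility. We replace it by
\[\eta\bullet A:=\eta A-\sum_{K\in\Kc_\tau}T_K\big((\eta-\eta(x_K))A\big).\]
Near $\Ic\cap K$ this equals $\eta(x_K)A$ plus an affine function, so $\eta\bullet A$ is admissible if $A$ is. The summands have disjoint supports, and by~\eqref{eq:TK} their $H^2$ norms are at most
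\begin{equation}\label{eq:cut}
CR_K^2\,\Big\|R_K\big(\sup_{B_K}|\nabla\eta|\big)|\nabla^2A|+|\nabla\eta||\nabla A|+|\nabla^2\eta||A|\Big\|_{\Ld^2(B_K)}.
\end{equation}

\begin{lem}[Well-posedness]\label{lem:wp}
There is $c_\tau>0$ such that, for any closed set $\Ic$ and any $G$ with $[G]$ bounded, equation~\eqref{eq:massive} has a unique admissible solution $A_G$ with $[\Dc A_G]$ bounded, and
\begin{equation}\label{eq:exp}
\int\eta|\Dc A_G|^2\le9\int\eta|G|^2\qquad\text{for }\eta=e^{c\langle\cdot-x_0\rangle},\quad|c|\le c_\tau,\quad x_0\in\R^d.
\end{equation}
\end{lem}

\begin{proof}
Let $\eta>0$ satisfy $|\nabla\eta|+|\nabla^2\eta|\lesssim c_\tau\eta$. Since $R_K\le1/\tau$, we deduce from~\eqref{eq:cut}, for $c_\tau$ small enough,
\[\int\eta^{-1}|\Dc(\eta\bullet A)-\eta\Dc A|^2\le\frac14\int\eta|\Dc A|^2.\]
Applied to standard cut-off functions, \eqref{eq:cut} also shows that compactly supported admissible potentials are dense among admissible ones for the norm $(\int\eta^{-1}|\Dc\Phi|^2)^{1/2}$. A solution with $\int\eta(|\Dc A|^2+|G|^2)<\infty$ can thus be tested with $\eta\bullet A$, which gives the inequality in~\eqref{eq:exp}. Decaying weights yield uniqueness. Existence follows from the Lax--Milgram theorem if $G\in\Ld^2(\R^d)$, and in general by truncating $G$ and using decaying weights. Growing weights are reached as limits of the bounded weights $\eta/(1+\eta/n)$.
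\end{proof}

Fix a sequence $(g_i)_{i\ge1}\subset C_c^\infty(B)$ with $|g_i|\le1$ and with dense span in $\Ld^2(B)$, and define the weak norm
\[|h|_{*,B_r(x)}^2:=\sum_{i\ge1}2^{-i}\Big|\fint_{B_r(x)}g_i(\tfrac{\cdot-x}r)\,h\Big|^2\le\Big(\fint_{B_r(x)}|h|\Big)^2.\]
A bounded sequence in $\Ld^2(B)$ with $|h_n|_{*,B}\to0$ converges weakly to $0$. Arguing by contradiction, any compact operator $T$ on a closed subspace of $\Ld^2(B)$ therefore satisfies
\begin{equation}\label{eq:Ehrling}
\|Th\|\le\alpha\|h\|_{\Ld^2(B)}+C_{\alpha,T}|h|_{*,B}\qquad\text{for all }\alpha>0.
\end{equation}

\begin{lem}[Caccioppoli inequality]\label{lem:Cacc}
For all $\alpha>0$, there is $C_\alpha$ such that any admissible solution of~\eqref{eq:massive} satisfies, for $r\ge r_\diamond(x)\vee C_\alpha$,
\[\fint_{B_r(x)}|\Dc A|^2\le\alpha\fint_{B_{2r}(x)}|\Dc A|^2+C_\alpha|\Dc A|_{*,B_{2r}(x)}^2+C_\alpha\fint_{B_{2r}(x)}|G|^2.\]
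\end{lem}

\begin{proof}
Take $x=0$ and write $|h|_p:=(\fint_{B_{2r}}|h|^p)^{1/p}$. As $\rho\ge1$ is Lipschitz, \eqref{eq:rd} implies $\sup_{B_{2r}}\rho^{d+6}\lesssim r$. For $r\gg1$, each ball $B_K$ that meets $B_{3r/2}$ thus lies in $B_{2r}$. Let $\eta\in C_c^\infty(B_{3r/2})$ be a standard cut-off for $B_r$. Let $A_1$ be the $\Ld^2(B_{2r})$ projection of $A$ onto affine functions, and set $A_0:=A-A_1$ and $\Phi:=\eta\bullet A_0$.

By~\eqref{eq:overlap}, \eqref{eq:cut}, H\"older's inequality, and~\eqref{eq:rd}, we find with $p:=\frac{2d}{d-1}$,
\begin{multline*}
|\Dc\Phi-\eta\Dc A|_2\lesssim r^{-\frac12}|\nabla^2A|_2+\big(r^{-1}|\nabla A_0|_p+r^{-2}|A_0|_p\big)\\
+\tau\big(r^{-1}|A_0|_2+|\nabla A_1|_2\big)+\tau^2|A_1|_2.
\end{multline*}
Rescale to the unit ball. By Rellich's theorem, the last three groups are norms of compact linear images of $\nabla^2A$, $\tau\nabla A$, and $\tau^2A$, respectively. Hence~\eqref{eq:Ehrling} gives, for $\alpha'>0$ and $r\gg_{\alpha'}1$,
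\[|\Dc\Phi-\eta\Dc A|_2\le\alpha'|\Dc A|_2+C_{\alpha'}|\Dc A|_{*,B_{2r}}.\]
Testing~\eqref{eq:massive} with $\Phi$ yields
\[\fint_{B_{2r}}\eta|\Dc A|^2\le|G|_2|\Dc A|_2+|\Dc A+G|_2\,|\Dc\Phi-\eta\Dc A|_2,\]
and we conclude by Young's inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:weight}}
Set $e:=|\Dc A_G|^2$ and $\alpha:=1/(4N_d)$, where $N_d\ge1$ is the dimensional overlap constant of Step~2. Enlarge $r_\diamond$ so that $r_\diamond\ge C_\alpha$.

\step1{Hole filling.}
In Lemma~\ref{lem:Cacc}, bound the weak norm by the $\Ld^1$ average, split the latter along a set $O$, and use the Cauchy--Schwarz inequality. We get a constant $\alpha_0>0$ such that, if $r\ge r_\diamond(x)$ and $|O\cap B_{2r}(x)|\le\alpha_0|B_{2r}|$, then
\begin{equation}\label{eq:hole}
\int_{B_r(x)}e\le2\alpha\int_{B_{2r}(x)\cap O}e+C\int_{B_{2r}(x)\setminus O}e+C\int_{B_{2r}(x)}|G|^2.
\end{equation}
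Apply this to the ball $B_{Lr}$ with $O=B_r$ and $L\gg1$. Absorbing the first term and adding $C\int_{B_r}e$ to both sides, we find $\int_{B_r}e\le\gamma\int_{B_{2Lr}}e+C\int_{B_{2Lr}}|G|^2$ for some $\gamma<1$. Item~(i) follows by iteration.

\step2{Hole filling on level sets.}
The function $H$ is lower semicontinuous, so $O_s:=\{H>s\}$ is open. We claim that there are $L>1$ and $\gamma<1$ such that for all $s>0$,
\begin{equation}\label{eq:level}
\int_{O_{Ls}}e\le\gamma\int_{O_s}e+C\int_{O_s}|G|^2.
\end{equation}
If $O_s=\R^d$, this is the energy estimate. Otherwise, for $x\in O_{Ls}$, set $r=r(x):=\frac1{10}\dist(x,\R^d\setminus O_s)$ and pick $z\notin O_s$ with $|x-z|=10r$. If $t\ge r_\diamond(y)$ and $12t\ge|y-z|$, then $B_t(y)\subset B_{13t}(z)$ and $13t\ge r_\diamond(z)$, whence
\begin{equation}\label{eq:avg}
\fint_{B_t(y)}h\le13^ds.
\end{equation}
Let $L>13^d$. The choice $y=x$ shows that $r>r_\diamond(x)$, since otherwise $H(x)\le13^ds$. For $y\in B_{2r}(x)\cap O_{Ls}$, \eqref{eq:avg} shows that an average exceeding $Ls$ is attained at a radius $t<r$, so that $M(h\mathds1_{B_{3r}(x)})(y)>Ls$. The weak $\Ld^1$ bound for $M$, and~\eqref{eq:avg} for $B_{3r}(x)$, give $|B_{2r}(x)\cap O_{Ls}|\lesssim r^d/L$. For $L\gg1$, \eqref{eq:hole} thus applies with $O=O_{Ls}$.

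Choose a maximal family of points $x_i\in O_{Ls}$ such that the balls $B_{r(x_i)/5}(x_i)$ are disjoint. As $r(\cdot)$ is $\frac1{10}$-Lipschitz, the balls $B_{r(x_i)}(x_i)$ cover $O_{Ls}$, while their doubles lie in $O_s$ and overlap at most $N_d$ times. Summing~\eqref{eq:hole}, we get
\[\int_{O_{Ls}}e\le\frac12\int_{O_{Ls}}e+C\int_{O_s\setminus O_{Ls}}e+C\int_{O_s}|G|^2,\]
and~\eqref{eq:level} follows as in Step~1.

\step3{Conclusion.}
Integrating~\eqref{eq:level} against $\theta s^{\theta-1}ds$ on $(0,n)$, we obtain
\[(L^{-\theta}-\gamma)\int\min(H,n)^\theta e\lesssim\int H^\theta|G|^2.\]
Choose $\theta$ with $L^{-\theta}>\gamma$ and let $n\uparrow\infty$.\qed

\section{Corrector estimates}

We say that a stationary field $h$ has \emph{CLT scaling} if $\E[h]=0$ and if, for all $q<\infty$ and $g\in C_c^\infty(\R^d)$,
\[\|[h]\|_q\lesssim_q1,\qquad\Big\|\int gh\Big\|_q\lesssim_q\|g\|_{\Ld^2(\R^d)}.\]
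The integral $\int gh$ is then defined by density for all $g\in\Ld^2(\R^d)$. We prove Theorem~\ref{th:cor} together with the following statement on fluxes, where
\begin{equation}\label{eq:FQ}
F_E:=\D(\psi_E)+E,\qquad Q_E:=F_E-\sum_KS_K^*F_E.
\end{equation}

\begin{prop}[Extended flux and flux corrector]\label{prop:flux}
For $|E|=1$, there are a stationary scalar field $p_E$ and a field $\zeta_E=(\zeta_{E,ijk})$ in $H^1_\loc$, skew-symmetric in $j,k$, such that $J_E:=2Q_E-p_E\Id$ satisfies
\[\Div(J_E)=0,\qquad(J_E-2\Bb E)_{ij}=\partial_k\zeta_{E,ijk}.\]
Moreover, $\|[J_E]\|_q\lesssim_q1$ and $\|[\zeta_E](x)\|_q\lesssim_q\mu_d(|x|)$ for all $q<\infty$.
\end{prop}

\begin{lem}\label{lem:CLT}
If $h$ has CLT scaling, so does $\partial_i\partial_j\triangle^{-1}h$, defined by duality. If $\nabla\phi$ has CLT scaling and $\fint_B\phi=0$, then $\|[\phi](x)\|_q\lesssim_q\mu_d(|x|)$.
\end{lem}

\begin{proof}
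The bound on averages of $\partial_i\partial_j\triangle^{-1}h$ is clear. For the local bound, split the Fourier multiplier with a smooth cut-off equal to $1$ near the origin. The low-frequency part has a kernel in $\Ld^2(\R^d)$ and thus produces a field with bounded pointwise moments. The high-frequency part is bounded on $\Ld^2(\R^d)$ and its kernel decays rapidly at infinity, so it is locally controlled by $\int\langle y\rangle^{-d-1}[h](y)\,dy$.

Next, $\fint_{B_1(x)}\phi-\fint_B\phi=\int\nabla h_x\cdot\nabla\phi$, where $-\triangle h_x=|B|^{-1}(\mathds1_{B_1(x)}-\mathds1_B)$ and $\|\nabla h_x\|_{\Ld^2(\R^d)}\lesssim\mu_d(|x|)$. Indeed, this identity holds with $\nabla h_x$ replaced by a compactly supported field with the same divergence, and the difference is an $\Ld^2$ limit of compactly supported divergence-free fields. Poincar\'e's inequality concludes the proof.
\end{proof}

Fix $|E|=1$. The quadratic potential $A^E:=\frac1d(Ex)\wedge x$ satisfies $\Div(A^E)=Ex$. We define the regularized corrector and its deformations by
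\begin{gather*}
\Psi^0_\tau:=-\sum_{K\in\Kc_\tau}T_KA^E,\qquad\Psi_\tau:=\Psi_\tau^0+A_{\Dc\Psi_\tau^0},\\
F_\tau:=\D(\Div\Psi_\tau)+E,\qquad Q_\tau:=F_\tau-\sum_{K\in\Kc_\tau}S_K^*F_\tau.
\end{gather*}
These fields are defined for every closed set $\Ic$, and they are stationary. The potential $\Psi_\tau+A^E$ is admissible, and $\int\Dc\Psi_\tau\cdot\Dc\Phi=0$ for all admissible $\Phi$ that decay exponentially in $H^2$. Since $|\Dc\Psi_\tau^0|\lesssim\min(\rho,1/\tau)^2$, estimate~\eqref{eq:exp} with $c<0$ gives $[\Dc\Psi_\tau]\le C_\tau$, and its expectation gives $\E[|\Dc\Psi_\tau|^2]\lesssim1$. In particular,
\[\Nc_s:=\big\|1+[\Dc\Psi_\tau]^2\big\|_s<\infty\qquad\text{for all }s<\infty.\]
The next estimate is proved in Section~\ref{sec:sens}.

\begin{prop}[Fluctuations of averages]\label{prop:sens}
Let $1/\theta<q<s<\infty$ and let $g$ be a deterministic test field. Both $Y=\int g\cdot\Dc\Psi_\tau$ and $Y=\int g:Q_\tau$ satisfy
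\[\|Y-\E[Y]\|_{2q}^2\lesssim_{q,s}\Nc_s\|g\|_{\Ld^2(\R^d)}^2.\]
\end{prop}

\subsection{Proof of Theorem~\ref{th:cor} and Proposition~\ref{prop:flux}}
The argument has three steps.

\step1{Buckling: $\Nc_s\lesssim_s1$ for all $s<\infty$, uniformly in $\tau$.}
Let $\gamma:=\frac{d-\beta}{d-\beta/2}<1$ and $1/\theta<q<s<q/\gamma$. By Proposition~\ref{prop:sens},
\[W:=\sum_{r\ge1\text{ dyadic}}r^{d-\frac\beta2}\big|\Dc\Psi_\tau-\E[\Dc\Psi_\tau]\big|_{*,B_r}^2\qquad\text{satisfies}\qquad\|W\|_q\lesssim_{q,s}\Nc_s.\]
Set $A:=\Psi_\tau-\Psi_\tau^0$ and $G:=\Dc\Psi_\tau^0$, so that $\fint_{B_r}|G|^2\lesssim1$ for $r\ge r_\diamond(0)$ by~\eqref{eq:rd}. Let $R$ be the smallest dyadic number above $r_\diamond(0)+W^{1/(d-\beta/2)}$. For dyadic $r\ge R$ we have $|\Dc A|_{*,B_{2r}}\lesssim1$, and Lemma~\ref{lem:Cacc} gives
\[\fint_{B_r}|\Dc A|^2\le\frac14\fint_{B_{2r}}|\Dc A|^2+C.\]
The supremum of these averages over $r$ is finite, hence $\fint_{B_R}|\Dc A|^2\lesssim1$. Proposition~\ref{prop:weight}(i) with $r=r_\diamond(0)$ then yields
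\[[\Dc\Psi_\tau]^2(0)\lesssim r_\diamond(0)^\beta R^{d-\beta}\lesssim r_\diamond(0)^d(1+W)^\gamma.\]
By H\"older's inequality, $\Nc_s\lesssim_{q,s}\|1+W\|_q^\gamma\lesssim_{q,s}\Nc_s^\gamma$. As $\Nc_s$ is finite and $q$ is arbitrarily large, the claim follows.

\step2{Limit $\tau\downarrow0$.}
Along a subsequence, $\nabla^2\Psi_\tau$ converges weakly in $\Ld^2(\Omega;\Ld^2_\loc)$ to a centered stationary field, which is the Hessian of a potential $\Psi$. Define $\psi_E:=\Div\Psi-\fint_B\Div\Psi$, and $F_E,Q_E$ by~\eqref{eq:FQ}. As $\Jc_\tau\uparrow\Ic$, we have $F_E=0$ a.e.\ in $\Ic$. For any field $F$,
\begin{equation}\label{eq:Sloc}
\Big[\sum_K|S_K^*F|\Big](x)\lesssim\rho(x)^{d+2}\|F\|_{\Ld^2(B_{C\rho(x)}(x))},
\end{equation}
and only clusters with $R_K\le2\rho(x)$ contribute. By Step~1 and the moments of $\rho$, it follows that $Q_\tau\rightharpoonup Q_E$. Step~1 and Proposition~\ref{prop:sens} now show that $\nabla^2\Psi$, $\nabla\psi_E$, and $Q_E-\E[Q_E]$ have CLT scaling. With Lemma~\ref{lem:CLT}, this gives the bounds of Theorem~\ref{th:cor}.

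We turn to the equation. For $R\ge1$, consider the random subspace of $\Ld^2(B_R)$ formed by the Hessians of potentials $\Phi\in H^2_0(B_R)$ with $\D(\Div\Phi)=0$ a.e.\ in $\Ic$. The projection of $\nabla^2\Psi_\tau$ onto it has norm $\lesssim_R\tau\|\Dc\Psi_\tau\|_{\Ld^2(B_R)}$. Hence, almost surely, $\int\triangle\Psi:\triangle\Phi=\int\nabla^2\Psi\cdot\nabla^2\Phi=0$ for all such $\Phi$.

The operator $(\mathcal L\Phi)_{ij}:=\triangle\Phi_{ij}-\partial_j(\Div\Phi)_i+\partial_i(\Div\Phi)_j$ is formally self-adjoint on potentials, and $\Div(\mathcal L\Phi)=0$. So $\mathcal L\Phi$ is an allowed test function for every potential $\Phi\in C_c^\infty$, and we get $\int\mathcal L\Psi:\triangle^2\Phi=0$. Since $\triangle^2C_c^\infty$ is dense in $\Ld^2(\R^d)$ and $\mathcal L\Psi$ has CLT scaling, we deduce $\mathcal L\Psi=0$. This entails $\int\triangle\Psi:\triangle\Phi=2\int\nabla\psi_E:\nabla\Div\Phi$. By (P2), we conclude that
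\begin{equation}\label{eq:EL}
\int F_E:\nabla v=0
\end{equation}
for all compactly supported divergence-free $v\in H^1(\R^d)^d$ with $\D(v)=0$ a.e.\ in $\Ic$.

\step3{Fluxes and minimality.}
For any compactly supported divergence-free $v$, we may test~\eqref{eq:EL} with $v-\sum_Kw_K[v]$, which gives $\int Q_E:\nabla v=0$. Define
\[p_E:=2\partial_i\partial_j\triangle^{-1}(Q_E-\E[Q_E])_{ij}.\]
For $v\in C_c^\infty(\R^d)^d$ with Leray projection $v_0$, we get $\int J_E:\nabla v=2\int(Q_E-\E[Q_E]):\nabla v_0$, which vanishes by density. Thus $\Div(J_E)=0$. With $\tilde J:=J_E-\E[J_E]$, define $\zeta_E$ by
\[\nabla\zeta_{E,ijk}=\nabla\triangle^{-1}(\partial_k\tilde J_{ij}-\partial_j\tilde J_{ik}),\qquad\fint_B\zeta_E=0.\]
Then $\partial_k\zeta_{E,ijk}=\tilde J_{ij}$, and Lemma~\ref{lem:CLT} gives the bounds on $J_E$ and $\zeta_E$.

Finally, let $v$ be divergence-free, with $\D(v)=0$ a.e.\ in $\Ic$ and with $\nabla v$ stationary in $\Ld^2(\Omega)$. The stationary sum $\sum_KS_K^*F_E:\nabla v$ is absolutely integrable by~\eqref{eq:Sloc}, and each term has zero spatial integral by~\eqref{eq:SK}. Its expectation therefore vanishes by Campbell's formula. The orthogonality of stationary gradients and solenoidal fields~\cite[Chapter~7]{JKO} then gives
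\[2\,\E[F_E:\D(v)]=\E[J_E:\nabla v]=\E[J_E]:\E[\nabla v].\]
The case $\E[\nabla v]=0$ shows that $\psi_E$ minimizes~\eqref{eq:cell}. It is unique, and linear in $E$, because $\E[|\nabla v|^2]=2\E[|\!\D(v)|^2]$ in that case. Jensen's inequality gives $\Bb\ge\Id$. As $\E[J_E]=2\E[Q_E]\in\Ms$, the choice $v=\psi_{E'}+E'x$ yields $\E[J_E]=2\Bb E$.\qed

\subsection{Proof of Proposition~\ref{prop:sens}}\label{sec:sens}
Write $\Psi=\Psi_\tau$. Let $\Ic'$ coincide with $\Ic$ outside $B_\ell(y)$, and mark the associated objects with a prime. With $t=t(y)$ as in~\eqref{eq:affected}, set
\[D_y:=B_t(y),\qquad m(y)^2:=\int_{D_y}(1+|\Dc\Psi|^2).\]
Let $T$ and $T'$ be the sums of the operators $T_K$ over the affected clusters of $\Ic$ and of $\Ic'$, respectively. Their values are supported in $D_y$, and
\[\|T\Phi\|_{H^2}+\|T'\Phi\|_{H^2}\lesssim t^C\|\nabla^2\Phi\|_{\Ld^2(D_y)}.\]
If $\Phi$ satisfies the constraint in the unaffected clusters of $\Kc_\tau$, then $\Phi-T\Phi$ is admissible for $\Ic$ and $\Phi-T'\Phi$ is admissible for $\Ic'$.

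\step1{Energy of the difference $V:=\Psi'-\Psi$.}
Let $\Xi:=T'(\Psi+A^E)$. Then $V+\Xi$ is admissible for $\Ic'$, and for every compactly supported $\Phi$ admissible for $\Ic'$,
\[\int\Dc(V+\Xi)\cdot\Dc\Phi=\int\Dc\Xi\cdot\Dc\Phi-\int\Dc\Psi\cdot\Dc(T\Phi).\]
The right-hand side is bounded by $Ct^Cm(y)\|\Dc\Phi\|_{\Ld^2(D_y)}$. By the Riesz theorem, $V+\Xi$ thus solves~\eqref{eq:massive} for $\Ic'$ with a datum supported in $D_y$. Lemma~\ref{lem:wp} shows that $V$ decays exponentially and that
\begin{equation}\label{eq:V}
\|\Dc V\|_{\Ld^2(\R^d)}+\|\Dc\Psi'\|_{\Ld^2(D_y)}\lesssim t^Cm(y).
\end{equation}

\step2{Sensitivity of $Y$.}
Let $G\in\Ld^2(\R^d)$ have compact support, so that $A_G$ decays exponentially. We test the equation for $A_G$ with $V-TV$, that for $\Psi$ with $A_G$, and that for $\Psi'$ with $A_G-T'A_G$. This gives
\begin{equation}\label{eq:dual}
\int G\cdot\Dc V=\int(\Dc A_G+G)\cdot\Dc(TV)-\int\Dc\Psi'\cdot\Dc(T'A_G).
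\end{equation}
If $Y=\int g\cdot\Dc\Psi$, we take $G:=g$. If $Y=\int g:Q_\tau$, we write $Y=\int\tilde g:F_\tau$ with $\tilde g:=g-\sum_{K\in\Kc_\tau}S_Kg$, and we choose $G$ such that $G\cdot\Dc\Phi=\tilde g:\D(\Div\Phi)$ for all $\Phi$ and $|G|\lesssim|\tilde g|$. In that case,
\[Y'-Y=\int G\cdot\Dc V+\int(\tilde g'-\tilde g):F_\tau',\]
where $\tilde g'-\tilde g$ is supported in $D_y$ and has norm $\lesssim t^C\|g\|_{\Ld^2(D_y)}$. In both cases $G$ does not depend on $y,\ell,\Ic'$, and~\eqref{eq:V}--\eqref{eq:dual} yield
\[(\partial_{y,\ell}Y)^2\lesssim t(y)^Cm(y)^2\int_{D_y}\big(|g|^2+|G|^2+|\Dc A_G|^2\big).\]
Integrating over $y$, we obtain
\begin{equation}\label{eq:carre}
\int(\partial_{y,\ell}Y)^2dy\lesssim\int Z\big(|g|^2+|G|^2+|\Dc A_G|^2\big),\qquad Z(x):=\int t(y)^Cm(y)^2\mathds1_{x\in D_y}\,dy.
\end{equation}

\step3{Conclusion.}
The stationary field $Z^+(x):=\sup_{B_1(x)}Z$ satisfies
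\[Z^+(0)\lesssim\iint t(y)^{C}\langle y\rangle^{-d-1}\langle z-y\rangle^{-d-1}\big(1+[\Dc\Psi]^2(z)\big)\,dz\,dy.\]
By the Minkowski and H\"older inequalities, $\|r_\diamond^dZ^+\|_{\bar q}\lesssim_{q,s}\ell^C\Nc_s$ for $\bar q:=\frac{q+s}2$. We apply Proposition~\ref{prop:weight}(ii) with $h:=(r_\diamond^dZ^+)^{1/\theta}$. Then $Z\lesssim H^\theta$, and since $H\le Mh$ and $\theta\bar q>1$, we have $\|H^\theta\|_{\bar q}\lesssim_{q,s}\ell^C\Nc_s$.

As $r_\diamond\ge R_K$ on $B_K$, we also have $\sup_{B_K}H\lesssim\inf_{B_K}H$. Using~\eqref{eq:overlap} and the fact that the fields $S_Kg$ have disjoint supports, we bound the right-hand side of~\eqref{eq:carre} by
\[C\int H^\theta(|g|^2+|G|^2)\lesssim\int H^\theta\rho^{d+4}|g|^2.\]
As $g$ is deterministic, the $\Ld^q(\Omega)$ norm of this quantity is $\lesssim_{q,s}\ell^C\Nc_s\|g\|_{\Ld^2(\R^d)}^2$. It remains to apply~\eqref{eq:SG}.\qed

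\section{Quantitative homogenization}

In this section we prove Theorem~\ref{th:hom}. We write $h^\e:=h(\frac\cdot\e)$ and
\[\mu:=\mu_d(\tfrac1\e),\qquad U^+:=U+B,\qquad b(x):=\big(1+\tfrac1\e\dist(x,\partial U)\big)^{-1}.\]

\subsection{Preliminary}
The letter $\Xc$ stands for any random variable that does not depend on $f$ and whose moments are all bounded uniformly in $\e$. The letter $X$ stands for any \emph{tame} field, that is, a nonnegative random field on $U^+$, not depending on $f$, such that $\|\sup_{U^+\cap B_\e(x)}X\|_q\lesssim_q1$ uniformly in $x$ and $\e$.

Tameness is preserved by sums, by products, and by taking suprema over the balls $B_{C\e\rho^\e(x)}(x)$. A union bound gives $\sup_{U^+}X\le\Xc\e^{-\alpha}$ for any fixed $\alpha>0$. By the previous sections, the following fields are tame:
\[\rho^\e,\qquad[(\nabla\psi,J)]^\e,\qquad\mu^{-1}[(\psi,\zeta)]^\e,\qquad\Big[\sum_K|S_K^*F|\Big]^\e,\qquad\omega:=\big(M(\rho^{2d+8})^{\frac12}\big)^\e.\]

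Let $\|f\|_{\Ld^2(U)}=1$, and set
\[u:=\Gc_\e f,\qquad u^0:=\bar\Gc f,\qquad\varphi_E:=\chi_\e\ast\partial_Eu^0,\qquad\Gamma:=\varphi_EF_E^\e.\]
With $M_\e h(x):=\sup_{r\ge\e}\fint_{B_r(x)}|h|$, define
\[m_1:=M_\e(\nabla u^0),\qquad m_2:=M_\e\big(|\nabla^2u^0|^{\frac{2d}{d+2}}\big)^{\frac{d+2}{2d}}.\]
The operator $M_\e$ is sublinear, commutes with translations, and is bounded on $\Ld^p(\R^d)$ for $p>1$. By difference quotients it is bounded on $H^1(\R^d)$, hence $\|m_1\|_{H^1}+\|m_2\|_{\Ld^2}\lesssim1$. The functions $m_1,m_2,b$ vary at most by a factor $Ct^d$ over distances $t\e$, $t\ge1$. Using the Poincar\'e--Sobolev inequality for the last bound, we also have
\[|\varphi|\lesssim m_1,\qquad|\nabla\varphi|\lesssim m_2,\qquad[\nabla u^0-\chi_\e\ast\nabla u^0]_\e\lesssim\e m_2.\]
All error terms will be estimated by means of
\begin{equation}\label{eq:tame}
\int_{U^+}Xm_1^2\le\Xc,\qquad\int_{U^+}Xk^2\le\Xc\e,\qquad\text{where }k:=\e\mu\,m_2+b\,m_1.
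\end{equation}
The first bound follows from the H\"older and Sobolev inequalities. For the second, the term with $m_2$ is controlled by $\sup X\le\Xc\e^{-1/2}$. For the term with $m_1$, let $p:=\frac{2d}{d-1}$. The embedding of $H^1$ into $\Ld^p$ of hypersurfaces parallel to $\partial U$ gives $\int_{U^+}b^2m_1^p\lesssim\e$. Since $\int_{U^+}b^2\lesssim\e$, we get
\[\int_{U^+}Xb^2m_1^2\le\Big(\int_{U^+}b^2X^d\Big)^{\frac1d}\Big(\int_{U^+}b^2m_1^p\Big)^{1-\frac1d}\le\Xc\e.\]

By the energy estimate and~\eqref{eq:tame}, the left-hand sides of~\eqref{eq:H1} and~\eqref{eq:L2} are at most $\Xc$. The complement of the event
\[\Omega_\e:=\{\rho^\e\le\e^{-1/2}\text{ on }U^+\}\]
has probability $O(\e^n)$ for every $n$. We may therefore assume $\e\ll1$ and argue on $\Omega_\e$.

Call a cluster $K$ \emph{interior} if $\e B_K^5\subset U$; in that case $\e(\Ic\cap K)\subset\Ic_\e(U)$. Call it a \emph{boundary cluster} if it is not interior and $\e B_K$ meets $U$. In the latter case we pick $y_K\in B_K^5$ with $\e y_K\in\partial U$ and set $\tilde B_K:=B_{6R_K}(y_K)$. Then
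\begin{equation}\label{eq:bdry}
B_K\subset\tilde B_K\subset B_K^{11},\qquad\e R_K\le\e^{\frac12},\qquad1\lesssim\rho^\e b\quad\text{on }\e\tilde B_K.
\end{equation}

\subsection{Proof of Theorem~\ref{th:hom}}
Item~(i) is proved in Steps~1--4. Fields defined only in $U$ are extended by zero.

\step1{Approximate equation for $\Gamma$: there is a field $\Rc$ on $U$ such that}
\vspace{-\baselineskip}
\begin{equation}\label{eq:static}
2\int_U\Gamma:\D(v)=\int_Uf\cdot v+\int_U\Rc:\nabla v\quad\text{for all }v\in V_\e,\qquad[\Rc]_\e\le X(\e\mu\,m_2+b^2m_1).
\end{equation}
We decompose
\begin{equation}\label{eq:decF}
2F_E=2\Bb E+\Div(\zeta_E)+p_E\Id+2\sum_KS_K^*F_E.
\end{equation}
The term $p_E\Id$ does not contribute, as $\Div(v)=0$. By skew-symmetry, for $v\in H^1_0(U)^d$,
\begin{equation}\label{eq:skew}
\int_U\varphi_E(\partial_k\zeta_{E,ijk})^\e\,\partial_jv_i=-\e\int_U\zeta^\e_{E,ijk}\,\partial_k\varphi_E\,\partial_jv_i.
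\end{equation}
Set $c_{K,E}:=\varphi_E(\e x_K)$ for interior clusters and $c_{K,E}:=0$ otherwise. By~\eqref{eq:SK} and the equation for $u^0$, the identity in~\eqref{eq:static} holds with
\[\Rc:=2(\varphi_E-\partial_Eu^0)\Bb E-\e\zeta_E^\e\nabla\varphi_E+2\sum_K(\varphi_E-c_{K,E})(S_K^*F_E)^\e.\]
On $\e B_K$, we have $|\varphi-c_K|\le X\e m_2$ for interior clusters, and $|\varphi|\le Xb^2m_1$ for boundary clusters by~\eqref{eq:bdry}. The bound on $\Rc$ follows.

\step2{Boundary correction.}
For $x\in U$, let $t(x):=\frac12\dist(x,\partial U)$ and
\[\psi_E^\partial(x):=\e\int_B\chi(y)\,\psi_E^\e(x-t(x)y)\,dy.\]
The maps $x\mapsto x-t(x)y$ are uniformly bi-Lipschitz on $\overline U$ and fix $\partial U$. Hence $\e\psi_E^\e-\psi_E^\partial\in H^1_0(U)^d$, and
\[\nabla\psi_E^\partial(x)=\int_B\chi(y)\,(\nabla\psi_E)^\e(x-t(x)y)\,\big(\Id-y\otimes\nabla t(x)\big)\,dy.\]
Where $t(x)\ge\e$, Theorem~\ref{th:cor} gives $\|\nabla\psi_E^\partial(x)\|_q\lesssim_q(\e/t(x))^{d/2}\lesssim b(x)$ and $\|\psi_E^\partial(x)\|_q\lesssim_q\e\mu$. At distance $O(\e)$ from $\partial U$, a change of variables bounds the local $\Ld^2$ norms of $\psi_E^\partial$ and $\nabla\psi_E^\partial$ by those of $\e\psi_E^\e$ and $(\nabla\psi_E)^\e$. Thus $[\psi^\partial]_\e\le X\e\mu$ and $[\nabla\psi^\partial]_\e\le Xb$. Define
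\[u^1:=u^0+(\e\psi_E^\e-\psi_E^\partial)\varphi_E\in H^1_0(U)^d,\qquad\Upsilon:=\D(u^1)-\Gamma.\]
The above bounds give
\begin{equation}\label{eq:u1}
[\Upsilon]_\e+[\nabla(\psi_E^\partial\varphi_E)]_\e\le Xk,\qquad[\nabla u^1]_\e\le X(m_1+k).
\end{equation}

\step3{Restoring the constraints, and proof of~\eqref{eq:H1}.}
By the Coifman--Rochberg theorem~\cite{CR}, the square root of a maximal function is a Muckenhoupt $A_1$ weight, with a constant depending only on $d$. This applies to $\omega\ge(\rho^\e)^{d+4}$. By~\cite[Theorem~5.2]{DRS}, the divergence equation in $U$, with zero boundary values and mean-zero data, is solvable with an $\Ld^2$ gradient estimate for any $A_2$ weight, the constant being controlled by the $A_2$ characteristic. As $\Div(u^1)=\operatorname{tr}\Upsilon$ has zero mean, we obtain $z\in H^1_0(U)^d$ with
\[\Div(z)=\Div(u^1),\qquad\int_U\omega|\nabla z|^2\lesssim\int_U\omega|\Upsilon|^2\le\int_{U^+}Xk^2.\]
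The field $u^2:=u^1-z$, extended by zero, is divergence-free in $\R^d$. We now make it rigid in each cluster.

For an interior cluster, we apply the rescaled Lemma~\ref{lem:wK} to $u^2-c_{K,E}(\e\psi_E^\e+Ex)$. Since $F_E=0$ in $\Ic$, this gives a divergence-free $w_K\in H^1_0(\e K)^d$ with $\D(w_K)=\D(u^2)$ in $\e(\Ic\cap K)$ and
\[\|\nabla w_K\|_{\Ld^2}\lesssim R_K^2\big\|\Upsilon-\D(z)+(\varphi_E-c_{K,E})F_E^\e\big\|_{\Ld^2(\e B_K)}.\]

For a boundary cluster, $\e\tilde B_K$ is a small ball centered on $\partial U$. Hence $\e\tilde B_K\setminus\overline U$ is star-shaped with respect to a ball of comparable radius. We apply (P1) in $\e\tilde B_K$, with $\vartheta$ a fixed bump function rescaled to that ball. The formula in (P1) shows that the resulting potential $A$ of $u^2$ vanishes outside $U$. Therefore $w_K:=\Div(\eta_K^\e A)$ belongs to $H^1_0(U)^d$, is divergence-free, is supported in $\e K$, and equals $u^2$ near $\e(\Ic\cap K)$. As $u^2$ vanishes on a fixed fraction of $\e\tilde B_K$, Poincar\'e's inequality and scaling give
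\[\|\nabla w_K\|_{\Ld^2}\lesssim R_K^2\|\nabla u^1-\nabla z\|_{\Ld^2(\e\tilde B_K)}.\]

The field $\hat u:=u^2-\sum_Kw_K$ belongs to $V_\e$. The $w_K$ have disjoint supports, and $m_1\le Xk$ on the balls $\e\tilde B_K$ by~\eqref{eq:bdry}. Summing the above bounds with~\eqref{eq:overlap} and~\eqref{eq:u1}, we find
\[\int_U|\nabla(\hat u-u^1)|^2+\int_U|\!\D(\hat u)-\Gamma|^2\le\int_{U^+}Xk^2.\]
For $v:=u-\hat u\in V_\e$, the equation for $u$ and~\eqref{eq:static} give
\[\int_U|\nabla v|^2=2\int_U|\!\D(v)|^2=2\int_U(\Gamma-\D(\hat u)):\D(v)-\int_U\Rc:\nabla v.\]
Together with~\eqref{eq:u1} and~\eqref{eq:tame}, this yields
\begin{equation}\label{eq:energy}
\int_U\big|\nabla(u-u^0-\e\psi_E^\e\varphi_E)\big|^2+\int_U|\!\D(u)-\Gamma|^2\le\int_{U^+}Xk^2\le\Xc\e.
\end{equation}
Poincar\'e's inequality for $u-u^1$ and the bound $\|\psi_E^\partial\varphi_E\|_{\Ld^2(U)}\le\Xc\e\mu$ complete the proof of~\eqref{eq:H1}.

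\step4{Proof of~\eqref{eq:L2}.}
Let $\|f'\|_{\Ld^2(U)}=1$, and mark the objects associated with $f'$ with a prime. Using~\eqref{eq:static} for $f$ and for $f'$, and $\int f\cdot u'=\int f'\cdot u=2\int\D(u):\D(u')$, we get
\[\int_Uf'\cdot u=2\int_U\Gamma:\Gamma'-\int_U\Rc:\nabla u'-\int_U\Rc':\nabla u-2\int_U(\D(u)-\Gamma):(\D(u')-\Gamma').\]
The last term is bounded by $\Xc\e$ thanks to~\eqref{eq:energy}. The same estimate shows that $\nabla u'$ is the sum of a field of $\Ld^2$ norm at most $\Xc\e^{1/2}$ and of a field $h$ with $[h]_\e\le Xm_1'$. By~\eqref{eq:static}, \eqref{eq:tame}, and the Cauchy--Schwarz inequality,
\[\Big|\int_U\Rc:\nabla u'\Big|\le\Xc\e+\int_{U^+}X(\e\mu\,m_2+b^2m_1)m_1'\le\Xc\e\mu,\]
and likewise for $\int_U\Rc':\nabla u$.

It remains to compute $2\int_U\Gamma:\Gamma'$. Fix $E,E'$ in the basis, and set
\[\phi:=\min\big(1,\tfrac1\e\dist(\cdot,\R^d\setminus U)\big)\,\varphi_E\varphi'_{E'},\qquad n:=\e m_1m_2'+\e m_2m_1'+b^2m_1m_1'.\]
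Then $|\phi-\varphi_E\varphi'_{E'}|+\e|\nabla\phi|\lesssim n$ in $U$, and $\int_{U^+}Xn\le\Xc\e$ by~\eqref{eq:tame}. Since $J_E$ is symmetric and divergence-free, \eqref{eq:decF} gives
\[2F_E:F_{E'}=2\Bb E:E'+\partial_k\big(\zeta_{E,ijk}E'_{ij}+J_{E,ik}\psi_{E',i}\big)+2\sum_KS_K^*F_E:F_{E'}.\]
We rescale this identity and test it with $\phi$. The second term is integrated by parts. In the third, \eqref{eq:SK} allows us to replace $\phi$ by $\phi-\phi(\e x_K)$. Both contributions are then bounded by $\mu\int_{U^+}Xn\le\Xc\e\mu$. Up to errors of this size, $2\int_U\Gamma:\Gamma'$ thus equals $2\int_U\varphi_E\varphi'_{E'}\Bb E:E'$, and the latter is
\[2\int_U\Bb\D(\bar\Gc f):\D(\bar\Gc f')+O(\e)=\int_Uf'\cdot\bar\Gc f+O(\e).\]
Hence $|\int_Uf'\cdot(u-u^0)|\le\Xc\e\mu$. As $\Xc$ depends on neither $f$ nor $f'$, this proves~\eqref{eq:L2}.

\step5{Proof of (ii).}
Let $\|f\|_{W^{1,\infty}(U)}=1$. By~\eqref{eq:SG}, the field $\mathds1_\Ic-\lambda$ has CLT scaling. Lemma~\ref{lem:CLT} provides $\xi$ with $\Div(\xi)=\mathds1_\Ic-\lambda$ and $\|[\xi](x)\|_q\lesssim_q\mu_d(|x|)$. Moreover, $(U\cap\e\Ic)\setminus\Ic_\e(U)$ lies within distance $s:=C\e\sup_{U^+}\rho^\e\le\Xc\e^{2/3}$ of $\partial U$. For $v\in H^1_0(U)^d$, Poincar\'e's inequality in this layer yields
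\begin{equation}\label{eq:force}
\Big|\int_U(\mathds1_{\Ic_\e(U)}-\lambda)f\cdot v\Big|\le\e\Big|\int_U\xi^\e\cdot\nabla(f\cdot v)\Big|+Cs^{\frac32}\|\nabla v\|_{\Ld^2(U)}\le\Xc\e\mu\|\nabla v\|_{\Ld^2(U)}.
\end{equation}
Hence $\|u_\e-(1-\lambda)\Gc_\e f\|_{H^1(U)}\le\Xc\e\mu$. Next, the Morrey and Sobolev inequalities on balls of radius $\e$ give
\[\big[\nabla\big(\e\psi_E^\e(\varphi_E-\partial_Eu^0)\big)\big]_\e(x)\le X(x)\,\e\mu\Big(\fint_{B_{2\e}(x)}|\nabla^2u^0|^{2d}\Big)^{\frac1{2d}}.\]
Since $u^0\in W^{2,2d}$, the mollifier can be removed from~\eqref{eq:H1} at the cost $\Xc\e\mu$. The two estimates in~(ii) now follow from~(i).

If $u^0$ has compact support in $U$, we run Steps~1--3 with its extension by zero. All terms that were bounded using $b$ then vanish in a fixed neighborhood of $\partial U$, outside of which $b\lesssim\e$. So the first inequality in~\eqref{eq:energy} holds with $k=\e\mu(m_1+m_2)$. As $m_1,m_2$ are deterministic, Minkowski's inequality gives the rate $\e\mu$.

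\step6{Proof of (iii).}
In this setting, \cite[Lemma~4.1 and Theorem~4.2]{DG22} provide a flux $J_E^\circ$ that equals $2F_E-\Sigma_E\Id$ outside $\Ic$ and satisfies
\[J_E^\circ=2\Bb E+(\bb:E)\Id+\Div(\zeta_E^\circ),\]
where $\zeta_E^\circ$ is skew-symmetric in its last two indices, and where $J_E^\circ,\zeta_E^\circ$ obey the bounds of Proposition~\ref{prop:flux}. Let $U_\e:=U\setminus\Ic_\e(U)$, and let $\mathcal Q$ be the pressure error in~(iii), with $c$ chosen so that $\int_{U_\e}\mathcal Q=0$. Bogovskii's construction, corrected near each particle as in~\cite[proof of Lemma~3.3]{DG22}, gives $v\in H^1_0(U)^d$, constant in each particle of $\Ic_\e(U)$, with $\Div(v)=\mathcal Q\mathds1_{U_\e}$ and $\|\nabla v\|_{\Ld^2(U)}\lesssim\|\mathcal Q\|_{\Ld^2(U_\e)}$. By the force balance,
\[\int_{U_\e}P_\e\Div(v)=2\int_U\D(u_\e):\nabla v-\int_{U_\e}f\cdot v.\]
We transform the right-hand side up to errors $\Xc\e^{1/2}\|\nabla v\|_{\Ld^2(U)}$. By~\eqref{eq:energy} and Step~5, we may replace $2\D(u_\e)$ by $2F_E^\e\partial_E\bar u$. We may then replace $2F_E$ by $J_E^\circ+\Sigma_E\mathds1_{\R^d\setminus\Ic}\Id$, since $\nabla v=0$ in $\Ic_\e(U)$ and the discarded particles lie in a layer of width $O(\e)$. Using~\eqref{eq:skew} for $\zeta^\circ$, then~\eqref{eq:force} and~\eqref{eq:hom}, we are left with
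\[\int_{U_\e}\big(\bar P+\bb:\D(\bar u)+(\Sigma_E\mathds1_{\R^d\setminus\Ic})^\e\partial_E\bar u\big)\Div(v).\]
Thus $\|\mathcal Q\|_{\Ld^2(U_\e)}^2\le\Xc\e^{1/2}\|\nabla v\|_{\Ld^2(U)}$, and~(iii) follows.\qed

\section{Lower bounds}

This last section contains the proof of Theorem~\ref{th:opt}; constants may now depend on $f$. As $\lambda>0$ and $\D(\psi_E)=-E$ in $\Ic$, we have $\nabla\psi_E\not\equiv0$ for all $E\ne0$. Steps~1 and~2 apply without change to $(\Gc_\e f,\bar\Gc f)$.

\step1{Proof of (i).}
For a unit vector $\nu$ and $E\ne0$, we claim that
\[\sigma(E,\nu):=\E\Big[\inf_{c\in\R^d}\fint_{B\cap\nu^\perp}|\psi_E-c|^2\Big]>0.\]
Otherwise, by stationarity, $\nabla\psi_E$ would be invariant under translations along $\nu^\perp$. Then $\int g\nabla\psi_E$ would not change when $g$ is replaced by the average of $n$ disjoint translates along $\nu^\perp$. This average has $\Ld^2$ norm $O(n^{-1/2})$, so Theorem~\ref{th:cor} would force $\nabla\psi_E=0$.

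Let $w:=u_\e-\bar u-\e\psi_E^\e\partial_E\bar u$, and let $x\in\partial U$ have normal $\nu(x)$. On $\partial U\cap B_\e(x)$ we have $w=-\e\psi^\e_{\D(\bar u)(x)}+O(\e^2|\psi^\e|)$. The trace and Poincar\'e inequalities give
\[\e^{-d}\int_{U\cap B_{2\e}(x)}|\nabla w|^2\gtrsim\e^{-2}\inf_{c\in\R^d}\fint_{\partial U\cap B_\e(x)}|w-c|^2.\]
The rescaled boundary converges smoothly to $\nu(x)^\perp$. By stationarity of $\nabla\psi$, continuity of traces, and $\e\mu\to0$, the expectation of the right-hand side tends to $\sigma(\D(\bar u)(x),\nu(x))$. Integrating over $x\in\partial U$ and using Fatou's lemma, we get
\[\liminf_{\e\downarrow0}\frac1\e\,\E\Big[\int_U|\nabla w|^2\Big]\gtrsim\int_{\partial U}\sigma(\D(\bar u),\nu)>0.\]

\step2{Proof of (ii).}
By Theorem~\ref{th:hom}, $\nabla(u_\e-\bar u)-(\nabla\psi_E)^\e\partial_E\bar u\to0$ in $\Ld^2(\Omega\times U)$. For $s>0$ and $U'\Subset U$, it follows that
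\[\frac{C}{(s\e)^2}\,\E\Big[\int_U|u_\e-\bar u|^2\Big]\ge\E\Big[\int_{U'}|\chi_{s\e}\ast\nabla(u_\e-\bar u)|^2\Big]\xrightarrow{\e\downarrow0}\int_{U'}\E\big[|\chi_s\ast\nabla\psi_{\D(\bar u)(x)}|^2\big]dx.\]
The limit is positive if $s$ is small enough and $U'$ is large enough.

\step3{Proof of (iii).}
Let $\Gc_\e^y$ and $V_\e^y$ be the solution operator and the velocity space after the disc $\overline B_\e(y)$ has been added to $\e\Ic$. The rescaled Poisson process has intensity of order $\e^{-2}$. Keeping only the first term in the Fock space expansion of the variance~\cite{LP}, for each coordinate in an orthonormal basis of $\Ld^2(U)^2$, we get
\begin{equation}\label{eq:chaos}
\E\big[\|\Gc_\e f-\bar\Gc f\|_{\Ld^2(U)}^2\big]\gtrsim\e^{-2}\int_U\big\|\E[(\Gc_\e-\Gc_\e^y)f]\big\|_{\Ld^2(U)}^2\,dy.
\end{equation}
Let $u^0:=\bar\Gc f$. Fix $x_0$ in a closed disc of $U$ on which $\D(u^0)$ does not vanish, and set $D_j:=B_{j\e^{1/4}}(x_0)$. The estimates below are uniform in $x_0$.

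We first construct a small force that generates the same strain near $x_0$. Let $\phi$ be the local stream function of $u^0-u^0(x_0)$ with $|\phi(x)|\lesssim|x-x_0|^2$. Let $\eta(x):=\eta_0(\log|x-x_0|/\log\e)$, where $\eta_0$ is smooth, vanishes on $(-\infty,\frac1{10}]$, and equals $1$ on $[\frac15,\infty)$. For $1\le j\le3$ we have $|\nabla^j\eta|\lesssim\mu^{-2}|x-x_0|^{-j}$, and these derivatives vanish in $B_{\e^{1/5}}(x_0)$. Hence
\[f':=-\Div\big(2\Bb\D(\nabla^\perp(\eta\phi))\big)\qquad\text{satisfies}\qquad\|f'\|_{\Ld^2(U)}\lesssim\mu^{-1}.\]
Moreover, $\bar\Gc(f-f')=u^0-\nabla^\perp(\eta\phi)$ is constant in $D_4$. By~\eqref{eq:H1},
\begin{equation}\label{eq:small}
\int_{D_3}|\nabla\Gc_\e(f-f')|^2\le\Xc\e.
\end{equation}

Since $\Gc_\e^yg$ is the orthogonal projection of $\Gc_\e g$ onto $V_\e^y$ for the energy, the bilinear form $\mathfrak b_y(g,g'):=\int_Ug'\cdot(\Gc_\e-\Gc_\e^y)g$ is symmetric, and for $y\in D_2$,
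\[\mathfrak b_y(g,g)=2\min_{v\in V_\e^y}\int_U|\!\D(\Gc_\e g-v)|^2\ge2\int_{B_\e(y)}|\!\D(\Gc_\e g)|^2.\]
By~\eqref{eq:energy}, $\Bb\ge\Id$, and $|D_1|\gtrsim\e^{1/2}$, this gives for small $\e$,
\[\E\Big[\fint_{D_2}\mathfrak b_y(f,f)\,dy\Big]\gtrsim\e^2\,\E\Big[\fint_{D_1}|\!\D(\Gc_\e f)|^2\Big]\gtrsim\e^2.\]
For an upper bound, we apply Lemma~\ref{lem:wK} to the new cluster that contains the added disc. By~\eqref{eq:affected}, we find on $\Omega_\e$,
\[\int_{D_2}\mathfrak b_y(g,g)\,dy\lesssim\e^2\Big(\sup_{U^+}\rho^\e\Big)^6\int_{D_3}|\nabla\Gc_\e g|^2,\]
while $\mathfrak b_y(g,g)\lesssim\|g\|_{\Ld^2(U)}^2$ always holds. With~\eqref{eq:small}, this yields
\[\E\Big[\fint_{D_2}\mathfrak b_y(f-f',f-f')\,dy\Big]=o(\e^2).\]
The Cauchy--Schwarz inequality for the averaged form now gives $\fint_{D_2}\E[\mathfrak b_y(f,f')]\,dy\gtrsim\e^2$. As $f'$ is deterministic with norm $\lesssim\mu^{-1}$, we deduce
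\[\fint_{D_2}\big\|\E[(\Gc_\e-\Gc_\e^y)f]\big\|_{\Ld^2(U)}^2\,dy\gtrsim\e^4\mu^2.\]
Averaging over $x_0$ and inserting the result into~\eqref{eq:chaos}, we obtain~(iii).\qed

\end{document}
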